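\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
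\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A generalized Springer correspondence for representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any representation $V$ of a complex reductive group $G$, we describe the category of equivariant sheaves on $V$ with nilpotent singular support. It splits into blocks, each controlled by a convolution algebra, and every simple object is a summand of a sheaf induced from a cuspidal one. Cuspidal sheaves are clean local systems on single orbits, and they exist only when $\dim V=\dim G$, up to a central torus. As a consequence, we prove Lusztig's microlocal characterization of the canonical basis for every quiver without loops. We also determine the span of the characteristic cycles of compactly supported modules over quantized quiver varieties, for every quiver without loops and every parameter. Its dimension is the one conjectured by Etingof and Bezrukavnikov--Losev.
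\end{abstract}

\section{Introduction}

Throughout, $G$ is a connected complex reductive group with Borel subgroup $B$, maximal torus $T\subset B$ and Weyl group $W$, and $V$ is a finite dimensional representation of $G$. A $B$-stable subspace $M\subset V$ gives a proper map $\tM=G\times^BM\to V$. We call the direct image of the constant sheaf a Springer sheaf. Its equivariant Ext algebra is the convolution algebra $H^G_\bullet(\tM\times_V\tM)$. Cri\c{s}an \cite{Cr} describes this algebra by poles and residues when $(V,M)$ is gluable; see \cite{Kl} for a residue construction of Coulomb branches. We address the complementary question: which sheaves on $V$ do such algebras control? For the adjoint representation, the answer is Lusztig's generalized Springer correspondence \cite{Lu1}. We give an answer for every $V$.

Let $\N\subset T^*V$ be the nullcone of the $G$-action on $T^*V=V\oplus V^*$. Call an equivariant complex on $V$ \emph{nilpotent} if its singular support lies in $\N$. We allow the equivariance to be twisted by a character of $\pi_1(G)$. A cocharacter $\lambda$ of $T$ has a centralizer $L_\lambda$ and a fixed subspace $V^\lambda$. There are functors $\Ind_\lambda$ and $\Res_\lambda$ relating sheaves on $V^\lambda/L_\lambda$ and on $V/G$. A simple nilpotent perverse sheaf is \emph{cuspidal} if $\Res_\lambda$ kills it whenever $(L_\lambda,V^\lambda)\neq(G,V)$. Let $Z_V$ be the largest central torus of $G$ acting trivially on $V$. Our main result is:

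\begin{theorem}[Theorems \ref{cusp} and \ref{blocks}]\label{introA}
\leavevmode
\begin{enumerate}
\item Every simple nilpotent perverse sheaf on $V$ is, up to shift, a summand of $\Ind_\lambda\cC$ for a cuspidal sheaf $\cC$ on some $V^\lambda$. The triple $(L_\lambda,V^\lambda,\cC)$ is unique up to conjugacy, and the category of nilpotent complexes is the direct sum of the corresponding blocks.
\item If $V$ carries a cuspidal sheaf $\cC$, then $\dim V=\dim G/Z_V$. Moreover, $\cC$ is the clean extension of a local system on a single orbit, whose stabilizer in $G/Z_V$ has unipotent identity component.
\end{enumerate}
\end{theorem}

The block of the trivial cuspidal sheaf is generated by the Springer sheaves of the subspaces $M=V_{\lambda>0}$ with $V^\lambda=0$. The other blocks are controlled by convolution algebras with coefficients in local systems. Decompositions of this kind are known for Lie algebras \cite{Lu1,Mi,Gu} and graded Lie algebras \cite{Lu3,LY}, where there are finitely many nilpotent orbits. We make no assumption on the orbits.

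The first application concerns a quiver without loops. Lusztig showed that the simple perverse sheaves forming the canonical basis are nilpotent, and conjectured the converse \cite[\S13]{Lu2}. Hennecart proved the converse for affine quivers \cite{He}. To our knowledge, the wild case was open.

\begin{theorem}[Theorem \ref{lusztig}]
For every quiver without loops, the simple untwisted equivariant perverse sheaves with nilpotent singular support are exactly the elements of Lusztig's canonical basis.
\end{theorem}

The second application uses twisted sheaves. Let $\mathfrak L$ be the Lagrangian fiber of a Nakajima quiver variety, whose top homology is a weight space $L_\omega[\nu]$ of an integrable module over a Kac--Moody algebra. A quantization parameter $c$ determines the subalgebra $\fa$ generated by the Cartan subalgebra and the real root spaces with $c\cdot\beta\in\Z$. Let $L_\omega^\fa$ be the $\fa$-submodule generated by all extremal weight spaces.

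\begin{theorem}[Theorem \ref{framed}]\label{introC}
For every quiver without loops and every $c$, the characteristic cycles of the modules supported on $\mathfrak L$ span a space of dimension $\dim L^\fa_\omega[\nu]$.
\end{theorem}

This is the dimension predicted by Bezrukavnikov and Losev \cite{BL}, who extended a conjecture of Etingof \cite{Et} on finite dimensional representations. Their conjecture was proved for finite and affine quivers in \cite{BL,Lo}. To read Theorem \ref{introC} as a count of simple modules, one also needs the injectivity of the characteristic cycle map, which \cite{BL} attributes to Baranovsky and Ginzburg. We neither prove nor use this injectivity.

The proof of Theorem \ref{introA} compares two bounds. Modulo induced sheaves, morphisms between nilpotent sheaves can be computed on a compact GIT quotient, so they satisfy Poincar\'e duality. On the other hand, Ext groups between perverse sheaves on $V$ vanish above degree $\dim V$. The two bounds are compatible only if $\dim V=\dim G/Z_V$. Comparisons of two dualities play a similar role in \cite{BL} and \cite{GY}, and Kirwan--Ness strata are used to study $D$-modules on quotient stacks in \cite{MN}.

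Section \ref{s2} collects the properties of induction, restriction and microlocal Hom. Theorem \ref{introA} is proved in Section \ref{s3}. Section \ref{s4} contains the applications to quivers.

\section{Induction and restriction}\label{s2}

\subsection*{Preliminaries on equivariant sheaves}

Sheaves are constructible, with coefficients in $\C$. Fix a character $c$ of $\pi_1(G)$, or equivalently a multiplicative rank one local system on $G$. Let $D(G,V)$ be the bounded derived category of $c$-twisted $G$-equivariant sheaves on $V$. Subgroups of $G$ carry the restricted twist. The \emph{constituents} of a complex are the composition factors of its perverse cohomology sheaves. The singular support $\Sing$ of a complex is the union of those of its constituents.

For a cocharacter $\lambda$ of $T$, let $P_\lambda\supset L_\lambda$ be the associated parabolic subgroup. Let $V_{\lambda\ge0}$ and $V_{\lambda>0}$ be the sums of the nonnegative and of the positive weight spaces. In the diagram
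$$V^\lambda/L_\lambda\xleftarrow{\ p\ }V_{\lambda\ge0}/P_\lambda\xrightarrow{\ q\ }V/G$$
the map $p$ is smooth and $q$ is projective. Put
$$\Ind_\lambda=q_*p^*,\qquad \Res_\lambda=p_*q^!.$$
These functors depend only on the signs of the roots and of the weights of $V$ on $\lambda$. So there are finitely many of them. Induction is transitive, and $\Ind_\lambda$ is left adjoint to $\Res_\lambda$. We also write $\Res_\lambda$ for hyperbolic restriction on other $G$-varieties. We use the following results.

\begin{itemize}
\item[(R1)] Up to shift, $\D\Res_\lambda\cong\Res_{-\lambda}\D$, where $\D$ is Verdier duality. In particular, $\Res_{-\lambda}$ is left adjoint to $\Ind_\lambda$ up to shift. Also, $\Res_\lambda F$ is the restriction of $q^!F$ to the fixed locus, and $\Res_\lambda$ commutes with $\boxtimes$. See \cite{Br,DG}.
\item[(R2)] If $h$ is a $\lambda$-invariant function, then $\Res_\lambda$ commutes with the vanishing cycles functor $\phi_h$. See \cite{Ri}. The proof there is written for \'etale sheaves, and applies equally in the classical topology.
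\item[(R3)] $\Ind_\lambda$ takes a simple perverse sheaf to a direct sum of shifts of simple perverse sheaves. This is the decomposition theorem for arbitrary semisimple perverse sheaves \cite{Mo}. The splitting is equivariant by the relative hard Lefschetz theorem.
\end{itemize}

\begin{lemma}\label{mackey}
For $R\in D(L_\lambda,V^\lambda)$, the complex $\Res_\mu\Ind_\lambda R$ has a finite filtration indexed by $w\in W_\mu\backslash W/W_\lambda$. Its graded pieces are shifts of $\Ind_{w\lambda}\Res_\mu({}^wR)$, where restriction is taken for $L_{w\lambda}$ and induction for $L_\mu$. If $\mu=\lambda$, the first step of the filtration is the unit $R\to\Res_\lambda\Ind_\lambda R$, with $w=1$.
\end{lemma}

\begin{proof}
Apply base change to the fiber product of $V_{\mu\ge0}/P_\mu$ and $V_{\lambda\ge0}/P_\lambda$ over $V/G$, and stratify it by the Bruhat decomposition. The stratum of $w$ is
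$$(V_{\mu\ge0}\cap V_{w\lambda\ge0})/(P_\mu\cap P_{w\lambda}).$$
It maps smoothly, with contractible fibers, to the fiber product of the correspondences defining $\Ind_{w\lambda}$ for $L_\mu$ and $\Res_\mu$ for $L_{w\lambda}$. A second base change gives the graded piece. For $\mu=\lambda$, the closed stratum is the diagonal, which defines the unit.
\end{proof}

Put $X=T^*V$ and $n=\dim V$.

\begin{lemma}\label{nil}
We have
$$\Sing(\Ind_\lambda R)\subset G\cdot(\Sing(R)+X_{\lambda>0}),\qquad \Sing(\Res_\lambda F)\subset\Sing(F)\cap X^\lambda.$$
Both functors preserve nilpotent complexes.
\end{lemma}

\begin{proof}
The first inclusion follows from the estimates for smooth pullback and proper pushforward \cite[5.4.4, 5.4.5]{KS}.

For the second, consider the points $(x,dh_x)$ such that $h$ is a polynomial on $V^\lambda$ with $h(x)=0$ and $(\phi_h\Res_\lambda F)_x\ne0$. They are dense in $\Sing(\Res_\lambda F)$ by \cite[\S8.6]{KS}. Extend $h$ to $V$ by the $\lambda$-invariant projection. By (R1) and (R2), the point $x$ lies in the support of $\phi_hF$. Hence $(x,dh_x)\in\Sing(F)$.

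Finally, $\N\cap X^\lambda$ is the nullcone of $L_\lambda$ in $X^\lambda$. Indeed, a $G$-unstable vector fixed by $\lambda$ is destabilized by a cocharacter commuting with $\lambda$, by \cite{Ke}. Also, the $G$-orbit closure of any point of $x+X_{\lambda>0}$, with $x\in X^\lambda$, contains $x$.
\end{proof}

\subsection*{Microlocal Hom}

Let $h(x,y,\xi)=\langle\xi,x-y\rangle$ on $V\times V\times V^*$. For $F,F'\in D(G,V)$, put
$$\M(F,F')=\phi_h(\D F\boxtimes F'\boxtimes\C_{V^*}),$$
where $\phi_h$ is normalized to be perverse exact. The two twists cancel, so this is an untwisted $G$-equivariant complex. It is a model for the functor $\mu hom$ of \cite{KS}.

\begin{lemma}\label{muhom}
The complex $\M(F,F')$ lives on $\{x=y\}=X$, and is supported in $\Sing(F)\cap\Sing(F')$. There are isomorphisms, natural in $F$ and $F'$:
\begin{enumerate}
\item $H^\bullet_H(X,\M(F,F'))\cong\Ext^\bullet_H(F,F')$ for every closed subgroup $H\subset G$;
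\item $\D\M(F,F')\cong\M(F',F)[2n]$;
\item $\Res_\lambda\M(F,F')\cong\M(\Res_{-\lambda}F,\Res_\lambda F')$, up to shift.
\end{enumerate}
\end{lemma}

\begin{proof}
Vanishing cycles are supported where $dh=(\xi,-\xi,x-y)$ lies in the singular support \cite[\S8.6]{KS}. This gives the first assertion.

Since $h$ is linear in $\xi$, dimensional reduction \cite[Theorem A.1]{Da} identifies the direct image of $\M(F,F')$ along $V^*$ with $\Delta^!(\D F\boxtimes F')=R\mathcal Hom(F,F')$. Here $\Delta$ is the diagonal embedding of $V$. This gives (1). For (2), use $\D\phi_h\cong\phi_h\D$, exchange $x$ and $y$, and use $\phi_{-h}\cong\phi_h$. Part (3) follows from (R1) and (R2).
\end{proof}

\section{Cuspidal sheaves and convolution algebras}\label{s3}

Call $\lambda$ \emph{proper} if it is not a cocharacter of $Z_V$, that is, if $(L_\lambda,V^\lambda)\ne(G,V)$. If $D(G,V)\neq0$, then the twist is trivial on $Z_V$ and descends to $G/Z_V$. Pullback from $D(G/Z_V,V)$ is then an equivalence on perverse sheaves and commutes with induction and restriction. So we can often assume that $Z_V$ is trivial.

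\begin{definition}
A simple nilpotent perverse sheaf is \emph{induced} if it is a constituent of $\Ind_\lambda R$, for some proper $\lambda$ and some nilpotent $R$.
\end{definition}

\begin{theorem}\label{cusp}
Assume that $Z_V$ is trivial. A simple nilpotent perverse sheaf $\cP$ is cuspidal if and only if it is not induced. In this case:
\begin{enumerate}
\item $\dim V=\dim G$.
\item $\Ext^\bullet_G(\cP,\cP)=\C$. For every simple perverse sheaf $\cP'\not\cong\cP$ in $D(G,V)$, nilpotent or not, $\Ext^\bullet_G(\cP,\cP')=\Ext^\bullet_G(\cP',\cP)=0$.
\item $\cP=j_!\cL[\dim O]=j_*\cL[\dim O]$ for an irreducible local system $\cL$ on an orbit $j:O\hookrightarrow V$. The stabilizers of points of $O$ have unipotent identity component.
\item If the twist is trivial and $\cL$ is the trivial equivariant local system, then $V=0$ and $G=1$.
\end{enumerate}
\end{theorem}

A \emph{cuspidal datum} is a triple $(L_\lambda,V^\lambda,\cC)$, where $\cC$ is a cuspidal sheaf for the action of $L_\lambda$ on $V^\lambda$. For a conjugacy class $\mathfrak c$ of cuspidal data, let $\mathcal S_{\mathfrak c}$ be the sum of the finitely many complexes $\Ind_\lambda\cC$ with $(L_\lambda,V^\lambda,\cC)\in\mathfrak c$. Let $D_{\mathfrak c}$ be the triangulated category generated by its summands.

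\begin{theorem}\label{blocks}
The category of nilpotent complexes is the direct sum of the categories $D_{\mathfrak c}$. The simple perverse sheaves in $D_{\mathfrak c}$ are the summands of $\mathcal S_{\mathfrak c}$, up to shift. They are in bijection with the simple graded modules, up to shift, over $\Ext^\bullet_G(\mathcal S_{\mathfrak c},\mathcal S_{\mathfrak c})$.
\end{theorem}

\begin{remark}
These Ext algebras are convolution algebras. Let $\cC$ and $\cC'$ be the clean extensions of $(O,\cL)$ and $(O',\cL')$, and put $\widetilde O=G\times^{P_\lambda}(O+V_{\lambda>0})$. By cleanness and base change, as in \cite[\S8.6]{CG},
$$\Ext^\bullet_G(\Ind_\lambda\cC,\Ind_{\lambda'}\cC')\cong H_\bullet^G(\widetilde O\times_V\widetilde O',\cL^\vee\boxtimes\cL')$$
up to regrading. For the datum $(T,0,\C)$, the variety $\widetilde O$ is $\tM$ with $M=V_{\lambda>0}$. This $M$ is a sum of full weight spaces, so the corresponding algebra with dilation equivariance is one of those computed in \cite{Cr}.
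\end{remark}

\begin{remark}
Let $G$ be semisimple and $V=\g$. For proper $\lambda$, the space $V^\lambda$ contains a trivial representation of $L_\lambda$, so it carries no nonzero nilpotent complexes. Hence every simple nilpotent sheaf on $\g$ is cuspidal and clean. This agrees with \cite{Lu1,Mi}.
\end{remark}

\begin{corollary}\label{connected}
Assume that the twist is trivial and that, for every $\lambda$, the points of $V^\lambda$ have connected stabilizers in $L_\lambda$. Then the simple nilpotent perverse sheaves are exactly the summands, up to shift, of the Springer sheaves of the subspaces $V_{\lambda>0}$, with $\lambda$ regular dominant and $V^\lambda=0$.
\end{corollary}

\begin{proof}
All irreducible equivariant local systems on orbits are trivial. By Theorem \ref{cusp}(4), every cuspidal datum has $L_\lambda=T$ and $V^\lambda=0$. Apply Theorem \ref{blocks}.
\end{proof}

\subsection*{Proof of Theorem \ref{cusp}}

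Let $\B=G/B$. Since $Z_V$ is trivial, the roots and the weights of $V$ span $\mathfrak t^*$. Choose a regular dominant character $\chi$ of $T$ lying in no proper subspace spanned by roots and weights. Linearize the $G$-action on $X\times\B$ by the corresponding ample line bundle on $\B$.

\begin{lemma}\label{git}
Every semistable point of $X\times\B$ is stable. The quotient $(\N\times\B)^{ss}/G$ is compact.
\end{lemma}

\begin{proof}
A closed orbit in the semistable locus has a reductive stabilizer. If this stabilizer is infinite, the orbit contains a point $(x,wB)$ fixed by a nonzero cocharacter $\lambda$ of $T$. Let $S\subset T$ be the largest torus killed by all the roots and weights which vanish on $\lambda$. Then $S$ fixes $(x,wB)$. By the choice of $\chi$, it acts nontrivially on the fiber of the line bundle. This contradicts semistability. So all closed semistable orbits have finite stabilizers, which proves the first claim. The quotient is projective over $\N/\!/G$, which is a point.
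\end{proof}

We use two complexes $\K$ on $\B$ in parallel. The first is the constant sheaf. The second is $\pi_*\C$, where $U$ is the unipotent radical of $B$ and $\pi:G/U\to\B$ is the natural $T$-torsor. Put
$$H^\bullet(F,F')=H^\bullet_G(X\times\B,\M(F,F')\boxtimes\K).$$
Let $H^\bullet_s(F,F')$ be the cohomology over the semistable locus, and $H_u^\bullet(F,F')$ the cohomology with support in its complement. We have an exact sequence
\begin{equation}\label{les}
H_u^i(F,F')\to H^i(F,F')\to H_s^i(F,F')\to H_u^{i+1}(F,F').
\end{equation}
The following table identifies $H^\bullet$, by Lemma \ref{muhom}(1), and defines an integer $d$ in each case.
\begin{center}
\begin{tabular}{c|c|c}
$\K$ & $H^\bullet(F,F')$ & $d$\\ \hline
$\C$ & $\Ext^\bullet_B(F,F')$ & $2n-2\dim B$\\
$\pi_*\C$ & nonequivariant $\Ext^\bullet(F,F')$ & $2n-\dim G$
\end{tabular}
\end{center}

\begin{lemma}\label{duality}
If $F$ or $F'$ is nilpotent, there is a perfect pairing
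$$H_s^i(F,F')\times H_s^{d-i}(F',F)\to\C,$$
natural in $F$ and $F'$.
\end{lemma}

\begin{proof}
Both complexes are supported in $\N\times\B$. By Lemma \ref{git}, we may apply Verdier duality on the compact Deligne--Mumford quotient of its semistable locus. Passing to the quotient shifts the dualizing complex by $-2\dim G$. For constant $\K$, Lemma \ref{muhom}(2) gives
$$d=2n+2\dim\B-2\dim G=2n-2\dim B.$$
Since $T$ is the product of a compact torus and $\mathbb R^{\dim T}$, we have $\pi_!\C\cong\pi_*\C[-\dim T]$. So in the second case $d$ increases by $\dim T$, and $2\dim B-\dim T=\dim G$.
\end{proof}

Call a morphism $f$ in $D(G,V)$ a \emph{ghost} if $\Res_\lambda f=0$ for every $\lambda\ne0$. The next lemma is a form of the ghost lemma, see \cite{Ch}.

\begin{lemma}\label{ghost}
There is an integer $N\geq1$ such that any composite of $N$ ghosts induces the zero map on $H_u^\bullet$, in either variable.
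\end{lemma}

\begin{proof}
The unstable locus of $X\times\B$ has a finite Kirwan--Ness stratification, see \cite{Ki} and \cite[\S2.1]{HL}. The strata can be ordered so that the initial unions are closed. Each stratum is $G\times^{P_\lambda}S^+$, for some $\lambda\ne0$, where $S^+$ is the attracting set of an open $L_\lambda$-stable subset $S^0\subset(X\times\B)^\lambda$.

Up to shift, the cohomology with support in this stratum is
$$H^\bullet_{L_\lambda}\big(S^0,\Res_\lambda\M(F,F')\boxtimes\Res_\lambda\K\big).$$
By Lemma \ref{muhom}(3), a ghost in either variable acts on it by zero. So a ghost lowers by one step the filtration of $H_u^\bullet$ defined by the closed unions of strata. Any positive $N$ which is at least the number of strata will do.
\end{proof}

\begin{lemma}\label{enough}
For every nilpotent $F$, there is a ghost $F\to F'$ such that $F'$ is nilpotent and all constituents of its cone are induced.
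\end{lemma}

\begin{proof}
Let $F'$ be the cone of the sum of the counits $\bigoplus_\lambda\Ind_\lambda\Res_\lambda F\to F$. The sum is over representatives of the finitely many sign patterns of nonzero cocharacters. After applying $\Res_\lambda$, the counit of $\lambda$ becomes a split epimorphism. So $F\to F'$ is a ghost. The other assertions follow from Lemma \ref{nil}.
\end{proof}

For constant $\K$, put $k=2\dim\B$ and choose $\omega\in H_G^k(\B)$ with $\int_\B\omega=1$. For $\K=\pi_*\C$, put $k=0$ and let $\omega$ be the unit section.

\begin{lemma}\label{key}
Let $\cP$ be a simple nilpotent perverse sheaf which is not induced. For each choice of $\K$, there are a ghost $f:\cP\to F$ and a class $e\in H^{d-k}(F,\cP)$ such that $e\circ f\ne0$ in $H^{d-k}(\cP,\cP)$.
\end{lemma}

\begin{proof}
By Lemma \ref{enough}, there are morphisms of nilpotent complexes
$$\cP\xrightarrow{f_1}F_1\xrightarrow{f_2}F_2\xrightarrow{f_3}F_3,$$
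each a composite of $N$ ghosts, whose cones have only induced constituents. Since $\cP$ is not induced, $f_3f_2f_1$ is nonzero on ${}^pH^0$.

Let $a=\omega\cdot f_2f_1\in H^k(\cP,F_2)$. Then $f_3\circ a\ne0$. For $\K=\pi_*\C$, this holds because $f_3f_2f_1$ is nonzero nonequivariantly. For constant $\K$, it follows by integrating over $\B$. By Lemma \ref{ghost}, the class $a$ does not come from $H_u^k(\cP,F_2)$. So its image in $H_s^k(\cP,F_2)$ is nonzero.

By Lemma \ref{duality}, there is $b\in H_s^{d-k}(F_2,\cP)$ with $\langle a,b\rangle\ne0$. Naturality gives
$$\langle\omega\cdot\mathrm{id}_\cP,\ b\circ f_2\circ f_1\rangle=\langle a,b\rangle\ne0.$$
By Lemma \ref{ghost}, the image of $b\circ f_2$ in $H_u^{d-k+1}(F_1,\cP)$ vanishes. So \eqref{les} lifts $b\circ f_2$ to a class $e\in H^{d-k}(F_1,\cP)$. The class $e\circ f_1$ restricts to $b\circ f_2\circ f_1\ne0$. Take $f=f_1$.
\end{proof}

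\begin{proof}[Proof of Theorem \ref{cusp}]
Suppose that $\cP$ is induced. By d\'evissage and (R3), it is a summand of a shift of $\Ind_\lambda R$, with $R$ simple and $\lambda\neq0$. By adjunction $\Res_\lambda\cP\ne0$, so $\cP$ is not cuspidal.

Now suppose that $\cP$ is not induced. Lemma \ref{key} for $\K=\pi_*\C$ gives $\Ext^{2n-\dim G}(\cP,\cP)\ne0$. On the other hand, $R\mathcal Hom(\cP,\cP)=\Delta^!(\D\cP\boxtimes\cP)$ lies in perverse degrees at most $n$, because the diagonal is cut out by $n$ equations. By Artin vanishing on $V$, we get $\Ext^i(\cP,\cP)=0$ for $i>n$. Hence $n\le\dim G$.

For constant $\K$ we have $d-k=2(n-\dim G)$. Negative Ext groups between perverse sheaves vanish, so Lemma \ref{key} gives $n\ge\dim G$. This proves (1). Moreover, $e\circ f$ is now a nonzero scalar endomorphism of $\cP$. So, after forgetting equivariance, $\mathrm{id}_\cP$ factors through a ghost. Therefore $\Res_\lambda\cP=0$ for all $\lambda\ne0$, and $\cP$ is cuspidal.

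(2) The identity of $\cP$ is a ghost. So $H_u^\bullet(\cP,\cP')=H_u^\bullet(\cP',\cP)=0$ for every perverse sheaf $\cP'$. By (1), Lemma \ref{duality} for constant $\K$ becomes
$$\Ext^i_B(\cP,\cP')^*\cong\Ext_B^{2\dim\B-i}(\cP',\cP).$$
Thus both graded spaces live in degrees between $0$ and $2\dim\B$. By Leray--Hirsch, $\Ext^\bullet_B\cong\Ext^\bullet_G\otimes H^\bullet(\B)$ as graded vector spaces. So $\Ext^\bullet_G$ is concentrated in degree $0$ in both orders, and (2) follows.

(3) Let $j:O\hookrightarrow V$ be an orbit whose closure does not contain the support of $\cP$. For any twisted equivariant local system $\mathcal E$ on $O$, the sheaf $\cP$ is not a constituent of $j_!\mathcal E$ or $j_*\mathcal E$. By (2),
$$\Ext^\bullet_G(j_!\mathcal E,\cP)=\Ext_G^\bullet(\cP,j_*\mathcal E)=0.$$
Taking for $\mathcal E$ the lowest cohomology sheaf of $j^!\cP$, and then the highest one of $j^*\cP$, we get $j^!\cP=j^*\cP=0$. As $\cP\neq0$, its support contains a dense orbit $O$, and $\cP$ is the clean extension of an irreducible local system $\cL$ on $O$. Now $H^\bullet_G(O)$ is a summand of $H_G^\bullet(O,\mathcal End\,\cL)=\Ext^\bullet_G(\cP,\cP)=\C$. So the stabilizer contains no nontrivial torus.

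(4) In this case $\Ext^\bullet_G(\cP,\C_V)$ is a shift of $H_G^\bullet(O)$, which is nonzero. By (2), $\cP=\C_V[n]$. By cleanness $O=V$, so $V=0$, and $G=1$ by (1).
\end{proof}

\subsection*{Proof of Theorem \ref{blocks}}

We first show that every simple nilpotent $\cP$ is a summand of a shift of some $\Ind_\lambda\cC$, with $\cC$ cuspidal. We use induction on $\dim G+\dim V$. If $\cP$ is cuspidal, take $\lambda=0$. Otherwise Theorem \ref{cusp}, applied to $G/Z_V$, shows that $\cP$ is induced. By (R3), it is a summand of a shift of $\Ind_\lambda R$, with $\lambda$ proper and $R$ simple nilpotent. Apply the inductive hypothesis to $R$, and use transitivity of induction. Conversely, all summands of $\mathcal S_{\mathfrak c}$ are nilpotent by Lemma \ref{nil}.

Next, suppose that $\Ext_G^\bullet(\Ind_\mu\cC',\Ind_\lambda\cC)\ne0$, with $\cC$ and $\cC'$ cuspidal. By adjunction and Lemma \ref{mackey}, there is $w\in W$ such that
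$$\Ext^\bullet_{L_\mu}\big(\cC',\Ind_{w\lambda}\Res_\mu({}^w\cC)\big)\ne0.$$
Since $\cC$ is cuspidal, $\mu$ is not proper for $(L_{w\lambda},V^{w\lambda})$. Since $\cC'$ is cuspidal, (R1) shows that $w\lambda$ is not proper for $(L_\mu,V^\mu)$. So the two pairs coincide. Theorem \ref{cusp}(2) then gives $\cC'\cong{}^w\cC$, because the vanishing of Ext groups for a quotient of $L_\mu$ by a central torus implies their vanishing for $L_\mu$. Hence distinct categories $D_{\mathfrak c}$ are orthogonal, and the decomposition follows.

The last assertion is the usual description of the simple modules over the Ext algebra of a semisimple complex, see \cite[\S8.6]{CG}. \qed

\section{The quiver case}\label{s4}

Let $Q$ be a finite quiver without loops, with vertex set $I$. For $\beta\in\mathbb N^I$, the group $G_\beta=\prod_iGL_{\beta_i}$ acts on the space $E_\beta$ of representations of dimension $\beta$. The nullcone of $T^*E_\beta$ consists of the nilpotent representations of the double quiver. Its intersection with the zero fiber of the moment map is Lusztig's Lagrangian variety $\Lambda_\beta$. So an equivariant complex is nilpotent exactly when its singular support lies in $\Lambda_\beta$.

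\begin{theorem}\label{lusztig}
A simple $G_\beta$-equivariant perverse sheaf on $E_\beta$ belongs to Lusztig's canonical basis if and only if its singular support lies in $\Lambda_\beta$.
\end{theorem}

\begin{proof}
Each pair $(L_\lambda,E_\beta^\lambda)$ is a product of pairs $(G_\gamma,E_\gamma)$.Stabilizers are unit groups of finite dimensional algebras, so they are connected. Thus Corollary \ref{connected} applies. Perturbing $\lambda$, we may assume that its eigenvalues on $\bigoplus_i\C^{\beta_i}$ are distinct. Then $G_\beta\times^B(E_\beta)_{\lambda>0}$ is the variety of representations with a stable complete flag of a given type. The simple summands of the direct images from these varieties form the canonical basis \cite{Lu2}.
\end{proof}

\subsection*{Twisted sheaves}

From now on, $Q$ has no oriented cycles. Every graph without loops has such an orientation. Let $\g_Q$ be the associated Kac--Moody algebra and $\n$ its positive part. Write $e_\beta$ and $f_\beta$ for root vectors of weights $\pm\beta$, when $\beta$ is a positive real root. We write $F\star F'$ for the induction of $F\boxtimes F'$ from $E_\beta\times E_{\beta'}$ to $E_{\beta+\beta'}$.

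The stalk Euler characteristic $\chi_F$ of a complex is an invariant constructible function. It determines the characteristic cycle $\CC(F)$, and $\chi_{F\star F'}$ is the Hall product $\chi_F\chi_{F'}$. We need three known facts.
\begin{itemize}
\item[(Q1)] The dimension vectors of indecomposable representations are the positive roots. A real root $\beta$ has a unique indecomposable $M_\beta$. See \cite{Ka}.
\item[(Q2)] The characteristic functions of the simple representations generate a copy of $U(\n)$. This is Schofield's theorem, see \cite[\S10]{Lu2}. Elements of $\n$ are supported on indecomposables \cite{Rie}. In particular, $e_\beta$ is a nonzero multiple of the characteristic function of the orbit of $M_\beta$.
\item[(Q3)] $\Lambda_\beta$ has $\dim U(\n)_\beta$ irreducible components \cite{KSa}. The map $\CC$ is injective on constructible functions and takes $U(\n)_\beta$ to cycles on $\Lambda_\beta$. So it identifies $U(\n)_\beta$ with $H_{\rm top}(\Lambda_\beta)$.
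\end{itemize}

Fix $c\in\C^I$, and twist the equivariance by the local system with monodromy $e^{2\pi\sqrt{-1}\,c_i}$ along the $i$-th determinant. Call $\beta$ \emph{integral} if $c\cdot\beta\in\Z$. Let $\n_c\subset\n$ be generated by the $e_\beta$, with $\beta$ real and integral. Let $\fa\subset\g_Q$ be generated by the Cartan subalgebra and the corresponding $e_\beta$ and $f_\beta$.

\begin{theorem}\label{unframed}
The Euler characteristics of the $c$-twisted nilpotent perverse sheaves on $E_\beta$ span $U(\n_c)_\beta$.
\end{theorem}

For the framed version, fix $v,w\in\mathbb N^I$ and put $R=E_v\oplus\bigoplus_i\operatorname{Hom}(\C^{w_i},\C^{v_i})$. Let $\mathfrak M$ be the Nakajima variety, for one of the standard stability conditions $\theta=\pm(1,\dots,1)$. Let $\mathfrak L\subset\mathfrak M$ be the fiber over $0$ of the map to the affine quotient.

Coherent modules over the quantization of $\mathfrak M$ with parameter $c$ form the quotient of the category of coherent $c$-twisted $G_v$-equivariant $D$-modules on $R$ by those with unstable singular support \cite{BL}. A module supported on $\mathfrak L$ has a characteristic cycle in $H_{\rm top}(\mathfrak L)$. Put $\omega=\sum w_i\omega_i$ and $\nu=\omega-\sum v_i\alpha_i$, where $\omega_i$ and $\alpha_i$ are the fundamental weights and simple roots. Let $L_\omega$ be the irreducible module of highest weight $\omega$.

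\begin{theorem}\label{framed}
There is an isomorphism $H_{\rm top}(\mathfrak L)\cong L_\omega[\nu]$, independent of $c$, which takes the span of the characteristic cycles of the modules supported on $\mathfrak L$ onto $L_\omega^\fa[\nu]$.
\end{theorem}

\begin{remark}
The conjecture in \cite{BL} is phrased using Nakajima's isomorphism $H_{\rm top}(\mathfrak L)\cong L_\omega[\nu]$. We construct our isomorphism directly and do not compare the two. This does not affect the dimension in Theorem \ref{introC}.
\end{remark}

\subsection*{Proof of Theorem \ref{unframed}}

Let $\Pi$ be the set of positive integral real roots $\gamma$ such that $s_\gamma$ keeps every other positive integral real root positive. This is the set of simple roots of the integral root system \cite[\S5.7]{MP}. Thus $(\gamma,\gamma')\le0$ for distinct $\gamma,\gamma'\in\Pi$, and every positive integral real root $\beta$ is a sum of elements of $\Pi$.

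If such a $\beta$ is not in $\Pi$, then $m=(\beta,\gamma)>0$ for some $\gamma\in\Pi$. The root $s_\gamma\beta$ is positive, and $e_\beta$ is proportional to $(\operatorname{ad}e_\gamma)^me_{s_\gamma\beta}$. Hence the $e_\gamma$ with $\gamma\in\Pi$ generate $\n_c$. Similarly, the $e_\gamma$, the $f_\gamma$ and the Cartan subalgebra generate $\fa$.

\begin{lemma}\label{divided}
For $\gamma\in\Pi$ and $k\ge1$, there is a unique simple twisted perverse sheaf $\cC_\gamma^{(k)}$ on $E_{k\gamma}$. It is nilpotent, and its Euler characteristic is a nonzero multiple of $e_\gamma^k$.
\end{lemma}

\begin{proof}
Suppose that a twisted complex has a nonzero stalk at a representation $x$. Then the twist is trivial on $\operatorname{Aut}(x)$. So the dimension vectors of the indecomposable summands of $x$ are integral roots.

The reflection $s_\gamma$ keeps positive every positive integral root other than $\gamma$, real or imaginary. Applying it shows that $\gamma+\dots+\gamma$ is the only decomposition of $k\gamma$ into positive integral roots. So twisted complexes on $E_{k\gamma}$ have nonzero stalks only on the orbit of $M_\gamma^{\oplus k}$. This orbit carries exactly one irreducible twisted local system, which has rank one. This proves existence and uniqueness.

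By (Q2), the Euler characteristic of $\cC_\gamma:=\cC_\gamma^{(1)}$ is a nonzero multiple of $e_\gamma$. The singular support of a perverse sheaf is the support of its characteristic cycle, so $\cC_\gamma$ is nilpotent by (Q3). Finally, $\cC_\gamma^{\star k}$ is nilpotent, has Euler characteristic a nonzero multiple of $e_\gamma^k$, and is a sum of shifts of $\cC_\gamma^{(k)}$.
\end{proof}

\begin{lemma}\label{monomial}
Every simple twisted nilpotent perverse sheaf is, up to shift, a summand of a product $\cC_{\gamma_1}\star\dots\star\cC_{\gamma_m}$ with $\gamma_j\in\Pi$.
\end{lemma}

\begin{proof}
Write a cuspidal datum as a product of pairs $(G_{\beta_j},E_{\beta_j})$, where each $\beta_j$ has connected support. By Theorem \ref{cusp}(3) and the connectedness of stabilizers, its cuspidal sheaf is an exterior product of cuspidal sheaves. By Theorem \ref{blocks}, it remains to show that a cuspidal sheaf $\cC$ on $E_\beta$, for $\beta$ with connected support, is some $\cC_\gamma$.

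Here $Z_{E_\beta}$ is the group of scalars. By Theorem \ref{cusp}(3), $\cC$ is the clean extension of a local system on the orbit of an indecomposable. So $\beta$ is an integral root. By Theorem \ref{cusp}(1), $\dim G_\beta-\dim E_\beta=1$, so $\beta$ is real.

If $\beta\notin\Pi$, then $e_\beta$ is a linear combination of products of at least two $e_\gamma$. So some $F=\cC_{\gamma_1}\star\dots\star\cC_{\gamma_m}$ with $m\ge2$ has a nonzero stalk at $M_\beta$. By cleanness $\Ext^\bullet_{G_\beta}(F,\cC)\ne0$. By adjunction, this contradicts cuspidality.
\end{proof}

We must still pass from summands to linear combinations. The next lemma adapts an argument of \cite[\S7]{Lu2} and \cite[\S3.2]{KL}. Fix $\gamma\in\Pi$. Let $\cI_k$ be the set of constituents of the complexes $\cC_\gamma^{(k)}\star\cP'$, with $\cP'$ simple nilpotent. By associativity, $\cI_{k+1}\subset\cI_k$.

\begin{lemma}\label{triangular}
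Let $\cP'$ be simple nilpotent. Counting shifts and multiplicities, $\cC_\gamma^{(k)}\star\cP'$ has at most one simple summand outside $\cI_{k+1}$.
\end{lemma}

\begin{proof}
Put $A=\cC_\gamma^{(k)}\boxtimes\cP'$, and write $\Ind$ and $\Res$ for the corresponding functors. Let $\mathcal J$ be the category of complexes whose constituents have the form $\cC_\gamma^{(k)}\boxtimes\cP''$ with $\cP''\in\cI_1$. Induction takes $\mathcal J$ to complexes with constituents in $\cI_{k+1}$. So we may assume that $A\notin\mathcal J$.

The cone $J$ of the unit $A\to\Res\Ind A$ lies in $\mathcal J$. Indeed, in each piece of Lemma \ref{mackey} with $w\ne1$, a nonzero part of the dimension vector $k\gamma$ moves to the front of the second factor. By the proof of Lemma \ref{divided}, this part is a multiple of $\gamma$, or else the piece vanishes.

Let $h$ be an endomorphism of $\Ind A$, with adjoint $h':A\to\Res\Ind A$. Let $s:A'\to A$ be the fiber of the composite $A\to J$. Then $h's$ factors through the unit. So $h\circ\Ind(s)=\Ind(u)$ for some $u:A'\to A$.

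Replace $A'$ by ${}^p\tau_{\le0}A'$; the cone of $s$ still lies in $\mathcal J$. Both $s$ and $u$ now factor through ${}^pH^0(A')$, in which $A$ has multiplicity one. So $u=zs$ for a scalar $z$. Hence $h-z$ factors through the induction of the cone of $s$, whose constituents lie in $\cI_{k+1}$. Therefore $h$ acts by the same scalar $z$ on all summands outside $\cI_{k+1}$. Taking for $h$ the projection onto one of them proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unframed}]
The span contains $U(\n_c)_\beta$, by Lemmas \ref{nil} and \ref{divided}. For the other inclusion, we use induction on $\beta$, the case $\beta=0$ being clear. By Lemma \ref{monomial}, every simple nilpotent $\cP$ lies in $\cI_1$ for some $\gamma\in\Pi$.

Fix this $\gamma$. On $E_\beta$, the set $\cI_k$ is empty for large $k$. If $\cP\in\cI_k\setminus\cI_{k+1}$, Lemma \ref{triangular} writes $\chi_\cP$ as a linear combination of $e_\gamma^k\chi_{\cP'}$ and Euler characteristics of elements of $\cI_{k+1}$. Descending induction on $k$ gives $\chi_\cP\in U(\n_c)$.
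\end{proof}

\subsection*{Proof of Theorem \ref{framed}}

Form the quiver $\widetilde Q$ by adding a vertex $\infty$ and $w_i$ arrows from $\infty$ to $i$. Then $R=E_{(v,1)}$. Extend $c$ to $\widetilde c$ by $\widetilde c_\infty=-c\cdot v$. Twisted $G_v$-equivariant perverse sheaves on $R$ are then the $\widetilde c$-twisted perverse sheaves for $\widetilde Q$.

\begin{lemma}\label{lift}
The characteristic cycles of modules supported on $\mathfrak L$ are exactly the restrictions to the semistable locus of the characteristic cycles of twisted nilpotent perverse sheaves on $R$.
\end{lemma}

\begin{proof}
The Riemann--Hilbert correspondence turns a nilpotent perverse sheaf into a module supported on $\mathfrak L$, with the same cycle.

Conversely, represent a module supported on $\mathfrak L$ by a coherent $D$-module $M$, with a $G_v$-stable good filtration. The sheaf on $\mathfrak M$ defined by $\gr M$ has projective support. For $k\gg0$, the $\theta^k$-semi-invariants of $\gr M$ are the global sections of its $k$-th twist. So they form a finite dimensional space, which generates $\gr M$ on the semistable locus.

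Let $M'\subset M$ be generated by the $\theta^k$-semi-invariants of $M$. Then $M/M'$ has unstable singular support. The isotypic components of $D(R)$ are finitely generated right $D(R)^{G_v}$-modules, so those of $M'$ are finite dimensional. Hence $\Sing(M')$ has finite image in $T^*R/\!/G_v$. This image is stable under dilation of covectors, and $\C[R]^{G_v}=\C$. So the image is the origin, and $\Sing(M')\subset\Lambda_{(v,1)}$. Thus $M'$ is holonomic. Its de Rham complex is a twisted nilpotent perverse sheaf with the same characteristic cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{framed}]
Let $\widetilde\n$ be the positive part of $\g_{\widetilde Q}$. Put $L=\bigoplus_{v'}\widetilde\n_{(v',1)}$ and $\widetilde U=\bigoplus_{v'}U(\widetilde\n)_{(v',1)}$. The space $L$ is an integrable $\g_Q$-module generated by the lowest weight vector $e_\infty$. So the Chevalley involution identifies it with $L_\omega$, and this involution preserves $\fa$. The real roots $(v',1)$ correspond to the extremal weight spaces. By the Poincar\'e--Birkhoff--Witt theorem, $\widetilde U/\widetilde U\n\cong L$ as left $\n$-modules.

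By (Q3), restriction of cycles to the semistable locus is a surjection $U(\widetilde\n)_{(v,1)}\to H_{\rm top}(\mathfrak L)$. By Lemma \ref{nil}, products with an unframed factor on one fixed side have unstable singular support. Reversing the order of the factors if necessary, the surjection therefore kills $\widetilde U\n$. Since $\dim H_{\rm top}(\mathfrak L)=\dim L_\omega[\nu]$ by \cite{Na}, it induces an isomorphism $L_{(v,1)}\cong H_{\rm top}(\mathfrak L)$. This isomorphism does not involve $c$.

By Lemma \ref{lift} and Theorem \ref{unframed}, the span of the characteristic cycles is the image of $U(\widetilde\n_{\widetilde c})_{(v,1)}$. This space is spanned by the products $a\,e_{(v',1)}\,b$, with $a,b\in U(\n_c)$ homogeneous and $(v',1)$ a real root. In degree $(v,1)$, the integrality of $(v',1)$ is automatic for such a product. So the image is the degree $(v,1)$ part of
$$L'=\sum_{x\text{ extremal}}U(\n_c)\,x\subset L.$$

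It remains to show that $L'$ is stable under $\fa$. For distinct $\gamma,\gamma'\in\Pi$, the vector $\gamma'-\gamma$ has squared length at least $4$, so $[f_\gamma,e_{\gamma'}]=0$. It is therefore enough to check that $f_\gamma x\in L'$ for every extremal vector $x$. Such a vector lies at an end of its $\gamma$-string. So $f_\gamma x$ is either zero, or a multiple of $e_\gamma^mx'$ for some $m\geq0$, where $x'$ is the extremal vector at the other end. Thus $L'$ is the $\fa$-module generated by the extremal vectors.
\end{proof}

\end{document}
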